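\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tt}{\mathbb T}
\newcommand{\one}{\mathbf1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}
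\DeclareMathOperator{\Imn}{Im}
\title[Quantum percolation conjecture on $\Z^d$]{Quantum percolation conjecture on $\Z^d$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove Anderson localization for slightly supercritical bond percolation
on $\Z^d$, for every $d\geq2$. On an interval of parameters above $p_c$, the
adjacency operator almost surely has a basis of exponentially decaying
eigenfunctions, and dynamical localization holds on the whole spectrum. In
particular, the quantum percolation threshold of the square lattice and of
the cubic lattice is strictly larger than the classical one.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

De Gennes, Lafore and Millot \cite{dGLM} introduced quantum percolation to
describe an electron in a disordered alloy. The electron hops along the open
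edges of a percolation configuration. It cannot escape when all clusters are
finite, and the basic question is whether an infinite cluster is enough to
let it escape. The expected answer is no: interference should keep all states
localized on an interval above the percolation threshold
\cite{KE,SAH}. Becker and Oltman \cite{BO} recently excluded absolutely
continuous spectrum on such an interval for regular trees. We prove the
conjecture on the Euclidean lattices, with pure point spectrum and absence of
transport.

Fix $d\geq2$. Each edge $e$ of $\Z^d$ is open ($\omega_e=1$) with probability
$p$ and closed ($\omega_e=0$) otherwise, independently. We write $\PP_p$ and
$\E_p$ for probability and expectation, and $p_c$ for the percolation
threshold. The Hamiltonian is
\[
 (A_\omega\psi)(x)=\sum_{y\sim x}\omega_{xy}\psi(y),\qquad\psi\in\ell^2(\Z^d).
\]

\begin{theorem}\label{thm:main}
For every $d\geq2$ there are $\varepsilon_d,m,\zeta,C>0$ such that the
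following hold for $p_c\leq p\leq p_c+\varepsilon_d$.
\begin{enumerate}
\item Almost surely, $\ell^2(\Z^d)$ has an orthonormal basis of
eigenfunctions of $A_\omega$, each of which satisfies
$|\psi(x)|\leq C_\psi e^{-m|x|}$.
\item For all $x,y\in\Z^d$,
\[
 \E_p\sup_{t\in\R}|\langle\delta_x,e^{-itA_\omega}\delta_y\rangle|
 \leq Ce^{-|x-y|^\zeta}.
\]
\end{enumerate}
\end{theorem}

Let $p_q$ be the infimum of those $p$ for which $A_\omega$ has continuous
spectrum with positive probability. Let $p_{\rm ac}$ be the corresponding
infimum for absolutely continuous spectrum.

\begin{corollary}\label{cor:threshold}
On $\Z^d$, for every $d\geq2$,
\[
 p_c<p_c+\varepsilon_d\leq p_q\leq p_{\rm ac}.
\]
\end{corollary}

No energy is excluded in Theorem~\ref{thm:main}. It covers the band centre
and the dense set of energies at which the density of states has atoms. The
constant $\varepsilon_d$ is not explicit, and we make no claim about larger
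$p$. We assume nothing about critical exponents. The proof does use the
recently established gluing inequality of Kozma and Nitzan and its consequence
that there is no infinite cluster at $p_c$. Both are stated in
Section~\ref{sec:inputs}.

\subsection{The strategy of the proof}
We first prove decay of the Green function at $p_c$. Outside an event of
superpolynomially small probability, a point is surrounded by many disjoint
cuts, each containing few open edges. This needs an almost polynomial bound on
the critical one-arm probability, which we derive from the gluing inequality.
A local surgery then shows that many of the cuts consist entirely of
\emph{links}. A link is a small configuration that acts as a strong barrier
with a random potential at each end. A chain of such cuts damps a wave at every
energy, whatever lies between the cuts.

By continuity this estimate survives slightly above $p_c$, up to a large
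scale. A multiscale analysis carries it to all scales. Here the usual tools
fail. Finitely supported eigenfunctions occur with positive density, so there is
no Wegner estimate uniform in the energy and no unique continuation. We
therefore never bound the norm of a resolvent. We count the solutions that
decay away from a defect. This count cannot increase with the distance from
the defect, and we show that it drops in each layer with a probability that is
only polynomially small. Inside a defect, solutions are controlled by the
fact that $A_\omega$ has integer entries.

\subsection{Relation to earlier work}
The closest result is \cite{BO}. Its proof uses the resolvent recursion of a
tree, which has no counterpart on $\Z^d$, and it leaves pure point spectrum
open. For trees with $p$ near one, Bordenave \cite{Bordenave} proved that
absolutely continuous spectrum exists. On $\Z^d$, finitely supported
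eigenfunctions and the jumps of the density of states were studied in
\cite{KE,CCFST,Veselic}. Bordenave, Sen and Vir\'ag \cite{BSV} showed that
the expected spectral measure on $\Z^2$ has a continuous part for every
$p>p_c$. These results do not determine the spectral type of the infinite
cluster.

For Bernoulli potentials, localization near the spectral edge was proved by
Bourgain and Kenig \cite{BK} in the continuum. On the lattice it was proved
by Ding and Smart \cite{DS}, Li and Zhang \cite{LZ}, and Li, Liu and Zhang
\cite{LLZ}. These proofs rest on forms of unique continuation. The
pure point result of \cite{OAI2} for the planar Anderson model concerns a
uniformly distributed potential. Our induction follows the scheme of
\cite{FS,vDK}, and it borrows free sites and the elimination of the energy from
\cite{BK,GK}. The idea of removing resonances layer by layer appears in
Imbrie's work \cite{Imbrie} on potentials with many values; see also
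\cite{LSZ}. Integrality was used for percolation Hamiltonians by Veseli\'c
\cite{Veselic}. Proposition~\ref{prop:chain} is in the spirit of Gou\"ezel's
pivotal times \cite{Gouezel}.

On the percolation side, Lemma~\ref{lem:cuts} extends Menshikov's analysis of
pivotal edges \cite{Menshikov} to cuts with several edges.
Proposition~\ref{prop:linkcuts} uses the method of Aizenman and Grimmett
\cite{AG}, with a rerouting by stable matchings as in \cite{Fleiner}. The use
of relays comes from \cite{KN}. Polynomial one-arm bounds are classical for
$d=2$ \cite{Grimmett} and known for $d\geq11$ \cite{KozmaNachmias,FvdH}.
The weaker Proposition~\ref{prop:onearm} is what we need in the remaining
dimensions.

Section~\ref{sec:analytic} contains the analytic estimates and constructs the
links. Section~\ref{sec:critical} proves decay at $p_c$.
Section~\ref{sec:msa} carries out the multiscale analysis and proves
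Theorem~\ref{thm:main} and Corollary~\ref{cor:threshold}.

\section{Notation and analytic estimates}\label{sec:analytic}

\subsection{Notation}
Distances are taken in the supremum norm $|\cdot|$. We put
$\Lambda_r(x)=\{y:|y-x|\leq r\}$, $\partial\Lambda_r(x)=\{y:|y-x|=r\}$,
$\Lambda_r=\Lambda_r(0)$ and $W^r=\{y:\dist(y,W)\leq r\}$. Lengths are rounded
to integers where necessary. Constants $c,C$ depend only on $d$ unless stated
otherwise.

An edge \emph{touches} $S$ if it has an endpoint in $S$. The set of open edges
with exactly one endpoint in $S$ is $\partial_\omega S$. We write
$A=A_\omega$, and $A_S$ for its restriction to $\ell^2(S)$. A \emph{solution
on $S$} is a function $\psi$ with $(A-E)\psi=0$ on $S$. The $\ell^2$ norm on
$S$ is $\|\cdot\|_S$, and $\|\cdot\|_1$ is the $\ell^1$ norm.

The spectrum lies in $I=[-2d,2d]$. Let $I_*$ be the set of transcendental
numbers in $I$. For $E\in I_*$ the Green function $G=(A-E)^{-1}$ exists on
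every finite graph.

Let $\Tt_L$ be the torus of side $2L+1$. The configuration around a vertex $x$
defines one on $\Tt_L$. To obtain it, identify the vertices of $\Tt_L$ with
$\Lambda_L(x)$, and give the edge from $y$ in direction $e_i$ the state of
$\{y,y+e_i\}$. Let $G_{L,x}$ be its Green function and put
\[
 \Theta_{L,x}(E)=\max\{|G_{L,x}(u,v)|:u,v\text{ at distance at least }L^{1/2}
 \text{ in }\Tt_L\}.
\]
If $\psi$ is a solution on $\Lambda_{L-1}(x)$, then applying $G_{L,x}$ to
$(A-E)(\psi\one_{\Lambda_{L-1}(x)})$ gives, for large $L$,
\begin{equation}\label{eq:poisson}
 |\psi(u)|\leq CL^d\,\Theta_{L,x}(E)\max_{L-1\leq|v-x|\leq L}|\psi(v)|,
 \qquad|u-x|\leq3L/4.
\end{equation}

\subsection{Solutions and their boundary values}
For finite $S$, let $b(S)$ be the set of endpoints in $S$ of the edges of
$\partial_\omega S$. Let $\cK_S$ be the smallest $A_S$-invariant subspace
containing $\delta_u$ for all $u\in b(S)$. Its orthogonal complement in
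$\ell^2(S)$ is spanned by the eigenfunctions of $A_S$ that vanish on $b(S)$.
These are finitely supported eigenfunctions of $A$. We call a solution on $S$
\emph{reduced} if $\psi|_S\in\cK_S$.

\begin{lemma}\label{lem:integer}
For $E\in I$ and $v\in\cK_S$,
\begin{equation}\label{eq:integer}
 \|v\|\leq e^{C|S|^2}\bigl(\|(A_S-E)v\|+\|v\|_{b(S)}\bigr).
\end{equation}
If $E\in I_*$, then every solution $\psi$ on $S$ is reduced, and
\begin{equation}\label{eq:inside}
 \|\psi\|_S\leq e^{C|S|^2}\max\{|\psi(u)|:u\text{ is an endpoint of an edge of }
 \partial_\omega S\}.
\end{equation}
\end{lemma}
\begin{proof}
Choose a basis of $\cK_S$ among the integer vectors $A_S^j\delta_u$, where
$j<|S|$ and $u\in b(S)$. Its Gram matrix has determinant at least one and norm
at most $C^{|S|}$. Its smallest eigenvalue is therefore at least
$e^{-C|S|^2}$. Now \eqref{eq:integer} follows from
\[
 \langle A_S^j\delta_u,v\rangle=E^jv(u)+\sum_{i<j}E^{j-1-i}
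 \langle A_S^i\delta_u,(A_S-E)v\rangle.
\]
For a solution, $(A_S-E)\psi|_S$ is supported on $b(S)$. If $A_S-E$ is
invertible, this gives $\psi|_S\in\cK_S$ and then \eqref{eq:inside}.
\end{proof}

Let $\kappa_{L,x}(E)\in[0,1]$ be the smallest constant such that
$|\psi(x)|\leq\kappa_{L,x}(E)\max_{\Lambda_L(x)}|\psi|$ for all reduced
solutions on $\Lambda_{L-1}(x)$.

\begin{lemma}\label{lem:lipschitz}
For $E,E'\in I$, we have
$|\kappa_{L,x}(E)-\kappa_{L,x}(E')|\leq e^{CL^{2d}}|E-E'|$.
\end{lemma}
\begin{proof}
Put $S=\Lambda_{L-1}(x)$. By \eqref{eq:integer} and duality, the map
\[
 (v,\beta)\longmapsto(A_S-E)v+\sum_{u\in b(S)}\beta_u\delta_u
\]
from $\cK_S\oplus\ell^2(b(S))$ to $\cK_S$ has a right inverse of norm at most
$e^{C|S|^2}$. A vertex outside the cube $S$ has at most one neighbour in it. So
any $\beta$ can be produced by prescribing values outside $S$. Given a reduced
solution $\psi$ at $E'$ bounded by one, we thus find $\chi$ of size at most
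$e^{C|S|^2}|E-E'|$ with $\chi|_S\in\cK_S$ and $(A-E)\chi=(E-E')\psi$ on $S$.
Then $\psi+\chi$ is a reduced solution at $E$. The claim follows by symmetry
in $E$ and $E'$.
\end{proof}

\subsection{Links}\label{sec:links}
A \emph{comb} is a path, called its backbone, with a copy of a fixed finite
rooted graph $F$ joined by one edge to each of its vertices. We allow $F$ to be
empty. Eliminating the copies of $F$ turns the eigenvalue equation into
\[
 \psi_{j-1}+\psi_{j+1}=V\psi_j,\qquad V=E+(A_F-E)^{-1}(\text{root},\text{root}).
\]
There are a constant $c>0$ and a finite list of graphs such that, for every
$E\in I_*$, one of them gives $|V|\geq2+c$. By compactness it suffices to
check this near each $E_0\in I$. If $|E_0|>2$, take $F$ empty. If $E_0=\pm2$,
take the $4$-cycle, for which $V$ has a pole at $E_0$. If
$E_0=2\cos\vartheta\in(-2,2)$, a path of $j$ vertices rooted at an end gives
$V=\cos\vartheta+\sin\vartheta\cot((j+1)\vartheta)$. For a suitable $j$ this is
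infinite or larger than $3$ in modulus. Given $E$, we fix such an $F$.

Let $M\geq2$. A \emph{link} consists of the following parts.
\begin{itemize}
\item A \emph{barrier}, which is a comb with $C_1M$ backbone vertices. One
backbone edge in its middle is called the \emph{central edge}.
\item Two \emph{terminals}, one joined to each end of that backbone.
\item At each terminal, a path of fixed length $C_1$ leading to the end of a
\emph{side comb} with $M+1$ backbone vertices. In the side comb the $j$-th
backbone edge is closed, for one $j\in\{1,\dots,M\}$. We call $j$ the
\emph{setting} of the terminal.
\end{itemize}
A link meets the rest of a graph only at its terminals. Eliminating all its
other vertices adds a potential at each terminal and a hopping term $\tau$
between the two terminals.

\begin{lemma}\label{lem:link}
If $C_1=C_1(d)$ is large, then for each $E\in I_*$ there is $\sigma\in(0,1]$
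such that the potentials for two different settings differ by at least $\sigma$,
and $|\tau|\leq\sigma^2/100$. A solution is bounded on the backbone of the barrier by its
largest modulus at the two terminals.
\end{lemma}
\begin{proof}
Let $P_0=1$, $P_1=V$ and $P_{j+1}=VP_j-P_{j-1}$. Then
$(|V|-1)^j\leq|P_j|\leq|V|^j$. The Green function at the end of a comb of
length $j$ is $\gamma_j=-P_{j-1}/P_j\in[-1,1]$. For $j<j'\leq M$,
\[
 |\gamma_j-\gamma_{j'}|=|P_{j'-j-1}|/|P_jP_{j'}|\geq|V|^{-2M}.
\]
The connecting path acts on $\gamma_j$ by a fractional-linear map of
determinant one with coefficients at most $C^{C_1}$. So we may take
$\sigma=C^{-C_1}|V|^{-2M}$. On the other hand,
$|\tau|=1/|P_{C_1M}|\leq(|V|-1)^{-C_1M}$, and $|V|-1\geq|V|^{c}$. Taking the
barrier length to be a sufficiently large multiple of $M$, with the length of the
connecting path fixed first, gives $|\tau|\leq\sigma^2/100$. (We
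use the one letter $C_1$ for both constants, chosen in this order.) The last
assertion is the maximum principle, which holds because $|V|>2$.
\end{proof}

A link can be drawn in the $(e_1,e_2)$-plane inside a cube $\Lambda_g(z)$ with
$g=CM$. Draw the barrier along $e_1$ and the side combs along $e_2$, with
the copies of $F$ on alternating sides. The connecting paths need only be
longer than the diameter of $F$ plus two. Join the terminals by straight open
segments to the points $z\pm(g+1)e_1$, and close all other edges touching the
cube. If $\omega$ has this form, we say that \emph{there is a link at $z$}.
All $M^2$ pairs of settings give the same number of open edges. Given that
there is a link at $z$, its settings are therefore independent and uniform.

\subsection{Decay along a chain of cuts}
\begin{proposition}\label{prop:chain}
Let $E\in I_*$. In a finite graph of degree at most $2d$, let
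$x\in U_1\subset\dots\subset U_n\not\ni y$, where $n\geq6$. Suppose that the edge
boundaries of the $U_i$ are disjoint, and that each consists of the central
edges of at most $k$ links. Suppose that all these links are disjoint, have
$M\geq2\cdot10^4k$, and have independent uniform settings. Then, for
$n_1\leq n$, with probability at least $1-2^{2-n_1}$,
\[
 |G(x,y)|\leq\exp\bigl(C|U_{n_1}|^2+C|U_{n+1-n_1}^c|^2-n/2\bigr).
\]
\end{proposition}
\begin{proof}
We may assume that no boundary is empty. Add two dummy indices $0$ and $n+1$,
which have no terminals. For $i<i'$, consider the part of the graph between
cuts $i$ and $i'$. Let $H_{ii'}$ be the Schur complement of $A-E$ for this part
onto the outer terminals of cut $i$ and the inner terminals of cut $i'$. We
include the potentials that the links produce at these terminals. Call
$(i,i')$ \emph{resonant} if $\|H_{ii'}^{-1}\|>4/\sigma$.

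The matrix $H_{ii'}$ is the sum of the diagonal matrix of these at most $2k$
potentials and a symmetric matrix that depends only on the settings of the cuts
strictly between $i$ and $i'$. Given the latter settings,
\begin{equation}\label{eq:resonant}
 \PP((i,i')\text{ is resonant})\leq2k/M\leq10^{-4}.
\end{equation}
Indeed, at a resonance the number of positive eigenvalues changes when all
the potentials are moved from $\sigma/3$ below their values to $\sigma/3$ above.
Move them one at a time. As a function of one potential, that number has at
most one jump, and at most one setting lies within $\sigma/3$ of the jump.

Start with all indices. As long as two consecutive remaining indices form a
resonant pair, delete them, except that dummy indices are never deleted. The deleted
pairs are nested or disjoint. The family of pairs is therefore determined by giving each
index one of five labels: kept, left member, right member, paired with $0$, or
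paired with $n+1$. Fix a possible family of $j$ pairs and an order in which it
can arise. The settings used in \eqref{eq:resonant} for one pair do not affect
the earlier pairs. So all $j$ pairs are resonant with probability at most
$10^{-4j}$. It follows that at least half of the indices are deleted with
probability at most $5^n10^{-n}=2^{-n}$. Likewise, the first $n_1$ indices are
all deleted with probability at most $\sum_{j\geq n_1}5^j10^{-2j}\leq2^{-n_1}$,
and the same holds for the last $n_1$.

Suppose none of these three events occurs. The Schur complement onto the
terminals of the remaining cuts is $H+\tau J$. Here $H$ is block diagonal,
$\|H^{-1}\|\leq4/\sigma$, $\|J\|\leq1$, and $J$ couples only consecutive
blocks. By the Neumann series, the entries of $G$ between blocks at distance
$b\geq1$ are at most $(8/\sigma)(\sigma/25)^b\leq e^{-b}$. Hence
$|G(u,v)|\leq e^{2-n/2}$ for terminals $u$ of the first remaining cut and $v$
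of the last one. By Lemma~\ref{lem:link}, the same bound holds at the endpoints
of their central edges. Apply \eqref{eq:inside} in each of the two variables.
\end{proof}

\section{The critical cluster}\label{sec:critical}
In this section $p=p_c$ and $\theta_r=\PP(0\lr\partial\Lambda_r)$.

\subsection{Inputs from percolation theory}\label{sec:inputs}
The following inequality is a form of Conjecture~1 of Kozma and Nitzan
\cite{KN}. We quote it from \cite[Proposition~2.1]{OAI}. Other proofs are in
\cite{Leder} and \cite[Theorem~1]{Gouere}.

\begin{theorem}[Gluing inequality]\label{thm:gluing}
Consider independent bond percolation on a finite graph, with arbitrary edge
probabilities in $[0,1]$. For a vertex $o$ and vertex sets
$Y\neq\varnothing$ and $T$,
\[
 \PP(o\lr Y,\ o\lr T)\geq\PP(o\lr Y)\min_{y\in Y}\PP(y\lr T).
\]
\end{theorem}

We also use
\begin{equation}\label{eq:inputs}
 \lim_{r\to\infty}\theta_r=0,\qquad\theta_r\geq cr^{1-d}.
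\end{equation}
The first statement follows from Theorem~\ref{thm:gluing} by
\cite[Theorem~6]{KN}; see \cite{Leder}. The second is classical; see
\cite{DCT}. For the Harris and BK inequalities and Russo's formula we refer to
\cite{Grimmett}.

\subsection{A bound on the one-arm probability}\label{sec:onearm}
\begin{proposition}\label{prop:onearm}
For all large $N$, we have $\theta_N\leq N^{-1/(\log\log N)^2}$.
\end{proposition}

We will show that slower decay would contradict the finite-size criterion of
Lemma~\ref{lem:criterion}. For finite $U\subset\Z^d$, a \emph{$U$-environment}
consists of a vertex $o\notin U$ and a law on configurations. Under this law the
edges touching $U$ are independent with parameter $p_c$. All other edges are
deterministic, and finitely many of them are open. By conditioning, an upper
bound valid in all $U$-environments remains valid when $U$ is enlarged. Put
\[
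 v(R)=\sup\PP\bigl(o\lr\Lambda_R,\ o\nlr\Lambda_R(Re_1)\bigr),
\]
where the supremum is over $\Lambda_{10R}$-environments.

\begin{lemma}\label{lem:criterion}
There is $c>0$ such that $v(R)\geq c$ for all $R\geq1$.
\end{lemma}
\begin{proof}
Suppose that $o\lr\Lambda_{100R}$ and $o\nlr\Lambda_{100R}(100Re_1)$. For
$j\in\{120,150\}$, use only the edges with an endpoint of norm at least
$(j-10)R$. In this graph $o$ reaches some cube $\Lambda_R(Ry)$ with $|y|=j$,
but not the cube with $y=je_1$. Since $\partial\Lambda_j$ is connected, there
are neighbours $y,y'\in\partial\Lambda_j$ such that the first cube is reached and
the second is not. This has probability at most $Cv(R)$. For $j=120$ the bound
also holds conditionally on the graph used for $j=150$. Hence
$v(100R)\leq(Cv(R))^2$. The same argument gives
$\theta_{20R}-\theta_{2000R}\leq Cv(R)$.

If some $v(R)$ were small enough, then $v(100^nR)\leq2^{-2^n}$ for all $n$.
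Since $\theta_r\to0$, we would get $\theta_{20\cdot100^nR}\leq C2^{-2^n}$. This
contradicts the lower bound in \eqref{eq:inputs}.
\end{proof}

\step{Patterns.}
Fix a large $N$ and put $\lambda=\log N$. A \emph{pattern of range $r$} is an
event $\cP$ determined by the edges inside $\Lambda_r$. Its \emph{weight} is
$\PP(\cP,\ 0\lr\partial\Lambda_{10r})$. Let $Z_\cP$ be the set of vertices at
which the translate of $\cP$ occurs. Let $Z_h$ be a \emph{ghost set}, which
contains each vertex independently with probability $h$ and is independent of
the edges. For $Z$ of either kind put
\[
 f(Z,w)=\sup\PP\bigl(o\lr W,\ o\nlr Z\cap W^{w/2}\bigr).
\]
The supremum is over all $W$ with $W^w\subset\Lambda_N$ and all
$W^w$-environments. We require $w\geq2$, and $w\geq2r$ for a pattern. The
function $f$ is nonincreasing in $w$, and
\begin{equation}\label{eq:stack}
 f(Z,10nw)\leq f(Z,w)^n.
\end{equation}
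To see this, let $W_j=\{x:\dist(x,W)=3jw\}$ for $1\leq j\leq n$. Consider the
graph of edges with an endpoint at distance at least $(3j-1)w$ from $W$. On the
event defining the left side, $o$ reaches $W_j$ but not $Z\cap W_j^{w/2}$ in
this graph. The graphs with larger $j$ do not touch $W_j^w$. So we may
condition successively, starting from $j=n$.

Call $(r,w,\pi)$ \emph{admissible} if $f(Z_\cP,w)\leq\frac12$ for every pattern
of range $r$ and weight at least $\pi$. Let $\cE$ be an event depending on the
edges and on a ghost set. For $u\in\Lambda_{r/4}$, let $g_u$ be the conditional
probability of $\cE$ given the edges inside $\Lambda_{r/2}(u)$. Put
$c_0=1/(d2^{d+2})$. We call $\cE$ \emph{$t$-predictable} if
$\cE\subset\{0\lr\partial\Lambda_{10r}\}$ and the average over $u$ of
$\PP(g_u\geq t\mid\cE)$ is at least $c_0$. For such an inclusion, $g_u>0$
implies $0\lr\partial\Lambda_{r/4}$, so that
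$\PP(\cE,\ g_u<t)\leq t\theta_{r/4}$. Thus
\begin{equation}\label{eq:predictable}
 \text{every }\cE\subset\{0\lr\partial\Lambda_{10r}\}\text{ is $t$-predictable
 with }t=\PP(\cE)/(2\theta_{r/4}).
\end{equation}

\begin{lemma}[Relays]\label{lem:relay}
Let $(r,w,\pi)$ be admissible and put $\bar w=\lambda^4w$. Consider a
$U$-environment with $W^{\bar w}\subset U\subset\Lambda_N$. Let $X$ be a set of
edges not touching $W^{\bar w}$. Let $T$ be a set of vertices determined by
$\xi$, the pair formed by the ghost set and the states of $X$.

Suppose that $W$ is a union of at most $C$ sets $W_i$. For each $i$, let $\cE^i$ be
$t$-predictable, with $t\geq1/N$ and $\PP(\cE^i)\geq2\pi/c_0$. Suppose that, for
$x\in W_i^{\bar w}$, the translate $\cE^i_x$ involves only edges touching $U$
and implies $x\lr T$. Let $\mathcal O$ be the event that $o\lr W$ without using
$X$. Then, for large $N$,
\begin{equation}\label{eq:relay}
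 \PP(o\lr T)\geq\frac{t^2}{20}\Bigl(\PP(\mathcal O)-\frac1N\Bigr).
\end{equation}
If $T$ is deterministic and $X=\varnothing$, then also
$\PP(\mathcal O,\ o\nlr T)\leq1-t+o(1)$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Let $\cP^i$ be the pattern that $g_u\geq t$ for at least a fraction $c_0/2$ of
the points $u$, where $g_u$ is defined from $\cE^i$. Its weight is at least
$c_0\PP(\cE^i)/2\geq\pi$. Put $n=\lambda^2\log\lambda$. Apply \eqref{eq:stack},
with exponent $3\lambda$ and with $X$ closed, to $n$ level sets of
$\dist(\cdot,W_i)$ spaced by $\lambda^{3/2}w$. We obtain the following outside
an event of probability $1/(2N)$. On $\mathcal O$ there are an index $i$ and
$n$ points of $Z_{\cP^i}\cap W_i^{\bar w/2}$, at mutual distances greater than
$r$, that are connected to $o$ without using $X$.

We cannot condition on the neighbourhoods of all possible such points, so we
condition on a sparse random set. Select each $u\in W^{3\bar w/4}$
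independently with probability $\lambda^{-2}/|\Lambda_{r/2}|$. Let $\cD$ be the
set of edges inside the cubes $\Lambda_{r/2}(u)$ with $u$ selected. Each edge
belongs to $\cD$ with probability at most $\lambda^{-2}$.

Fix $i$, $x$ and $u$ with $|u-x|\leq r/4$. Condition on $u$ being selected and on the
edges inside $\Lambda_{r/2}(u)$. Suppose that $\cE=\cE^i_x$ then has
probability $g\geq t$. Say that $(x,u)$ is \emph{spoiled} if
$\PP(\cE\mid\omega_\cD)<(1-\lambda^{-1/4})g$. Let $\mathcal B$ be the set of
$\omega$ for which this has probability greater than $\lambda^{-1/5}$ over $\cD$.
We claim that $\PP(\mathcal B)\leq N^{-3d}$.

Otherwise both $\nu=\PP(\cdot\mid\cE)$ and $\nu=\PP(\cdot\mid\mathcal B)$ have
relative entropy $H(\nu\mid\PP)\leq3d\lambda$. Since $\PP$ is a product measure,
the chain rule and convexity give Shearer's inequality
$\E_\cD H(\nu_\cD\mid\PP_\cD)\leq\lambda^{-2}H(\nu\mid\PP)$ for the marginals on
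$\cD$. By Pinsker's inequality,
$\E_\cD\|\nu_\cD-\PP_\cD\|_{\rm TV}\leq C\lambda^{-1/2}$. For the first choice
of $\nu$, this shows that $(x,u)$ is spoiled with probability at most
$C\lambda^{-1/4}$. The second choice shows that the same bound holds given
$\mathcal B$. This contradicts the definition of $\mathcal B$ and proves the
claim. We discard all the events $\mathcal B$, at a total cost of at most
$1/(2N)$. None of them depends on $\xi$.

Fix a remaining configuration in $\mathcal O$. The $n$ points give between
$cn|\Lambda_{r/2}|$ and $n|\Lambda_{r/2}|$ pairs $(x,u)$ with $g\geq t$, and
the points $u$ are distinct. Some pair is selected with probability at least
$1-\lambda^{-c}$. The expected number of selected spoiled pairs is at most
$\lambda^{-1/5}\log\lambda$. So, with probability $1-o(1)$ over $\cD$, there is a
vertex $x$ connected to $o$ off $X$ with
$\PP(\cE^i_x\mid\omega_\cD)\geq(1-o(1))t$.

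The choice of $x$ is independent of $\xi$. With conditional probability at least
$t/4$, therefore, $x$ belongs to
\[
 Y=\{y:\PP(y\lr T\mid\cD,\omega_\cD,\xi)\geq t/4\}.
\]
Given $(\cD,\omega_\cD,\xi)$, the sets $Y$ and $T$ are fixed and the edges are
independent. Theorem~\ref{thm:gluing} now gives \eqref{eq:relay}. In the
deterministic case, use the threshold $(1-o(1))t$ in the definition of $Y$.
\end{proof}

\step{Steering.}
An \emph{orthant face} of $\Lambda_s$ is a set
$F=\{y:\sigma_iy_i=s,\ 0\leq\sigma_jy_j\leq s\text{ for all }j\}$ with signs
$\sigma_j$. The symmetries of the lattice permute the $d2^d$ orthant faces
transitively. So the event $\cE^F=\{0\lr F\text{ in }\Lambda_s\}$ has
probability at least $\theta_s/(d2^d)$. Given $z\in\R^d$, take $i$ with $|z_i|$
maximal and signs opposite to those of $z$. Then, in the Euclidean norm,
\[
 \|z+y\|^2\leq\|z\|^2-2s\|z\|/\sqrt d+ds^2,\qquad y\in F.
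\]
Let $s=\rho/(2d^2)$. It follows that there is $c_1=c_1(d)>0$ such that
$\|z\|\leq(1+c_1)\rho$ implies $\|z+y\|\leq(1-c_1)\rho$ for all $y\in F$.
Consequently, when $\bar w=o(\rho)$, the events $\cE^F$ satisfy the geometric
hypothesis of Lemma~\ref{lem:relay} whenever $W$ and $T$ are Euclidean balls of
radius $\rho$ whose centres are at most $c_1\rho$ apart. We call this use of
the lemma a \emph{steering step}.

\begin{proof}[Proof of Proposition~\ref{prop:onearm}]
Put $a=(\log\lambda)^{-2}$ and suppose that $\theta_N>N^{-a}$. Define
\[
 h(w)=\max\bigl(w^{-d},\ \inf\{h:f(Z_h,w)\leq\tfrac12\}\bigr),\qquad h(1)=1.
\]
This function is nonincreasing and at most one. Its reciprocal measures the
mass that any cluster collects while travelling a distance $w$. Let $D=2d+2$,
and let $L\leq N$ maximize $\theta_r^{1/a}h(r)r^D$ over $1\leq r\leq N$.
Comparison with $r=N$ gives $L\geq N^{1/2}$. By maximality and monotonicity,
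\begin{equation}\label{eq:regular}
 \theta_r\leq(L/r)^{Da}\theta_L,\qquad h(r)\leq(L/r)^Dh(L),\qquad1\leq r\leq L.
\end{equation}
Put $\beta=1/(8(48D+1))$. We claim that the following holds for every
$K\geq\lambda^5$.
\begin{quote}
$\mathrm H(K)$: there is $r\geq0$ with $\theta_{r/4}\leq K^{4Da}\theta_L$ such
that $(r,\max(2,L/K),K^{-\beta}\theta_L)$ is admissible.
\end{quote}
If $K^3\geq L$, take $r=0$. The only pattern is then the sure event, and
$\theta_L\geq L^{-2a}\geq K^{-6a}$. It remains to deduce $\mathrm H(K)$ from
$\mathrm H(K^{2/\beta})$ when $K^3<L$. All terms $o(1)$ below tend to zero as
$N\to\infty$, uniformly in $K$.

The interval $[L/K^2,L/K^{3/2}]$ contains at least $1/(24\beta)$ consecutive
intervals of ratio $K^{6\beta}$. By \eqref{eq:regular}, one of them, say
$[rK^{-\beta},rK^{5\beta}]$, satisfies
\begin{equation}\label{eq:hratio}
 h_-\leq K^{48D\beta}h_+,\qquad h_-=h(rK^{-\beta}),\quad h_+=h(rK^{5\beta}).
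\end{equation}
We use this $r$. It satisfies $\theta_{r/4}\leq K^{4Da}\theta_L$. We apply
Lemma~\ref{lem:relay} with the triple from $\mathrm H(K^{2/\beta})$, for which
$\bar w\leq2r/\lambda$. By \eqref{eq:predictable}, arm events at scale $r$ of
probability at least $K^{-\alpha}\theta_L$, with $\alpha\leq1$, can be used
there with $t=K^{-\alpha-o(1)}$.

\step{An upper bound on mass.}
Let $\mathfrak m(y)$ be the size of the cluster of $y$ in $\Lambda_{500r}(y)$.
We claim that
\begin{equation}\label{eq:mass}
 \PP\bigl(\mathfrak m(0)>2/h_+,\ 0\lr\partial\Lambda_r\bigr)
 \leq K^{-2\beta}\theta_L.
\end{equation}
Otherwise, with probability at least $\frac12K^{-2\beta}\theta_L$, the origin
is connected to $\partial\Lambda_r$ and, within $\Lambda_{500r}$, to
$Z=Z_{h_+/2}$. Apply \eqref{eq:relay} with this event and
$T=Z\cap W^{1000r}$. Either $\PP(o\lr W)\leq\frac12$, or $o\lr T$ with probability
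at least $K^{-4\beta-o(1)}$. So $f(Z,2000r)\leq1-K^{-4\beta-o(1)}$, and
\eqref{eq:stack} gives $f(Z,rK^{5\beta})\leq\frac12$. By the definition of $h$,
this forces $h_+=(rK^{5\beta})^{-d}$. But then the event in \eqref{eq:mass} is
empty. This proves the claim.

\step{Reaching a pattern from a distance.}
Let $\cP$ be a pattern of range $r$ and weight at least $K^{-\beta}\theta_L$,
and let $|z|=100r$. Condition on the edges inside $\Lambda_r$, and close the
edges not touching $\Lambda_{200r}$. This gives a
$(\Lambda_{200r}\setminus\Lambda_r)$-environment with $o=0$. The sphere
$\partial\Lambda_{10r}$ is covered by $C$ Euclidean balls of radius $r$. From
each of them, $C$ steering steps with centres in
$\Lambda_{100r}\setminus\Lambda_{9r}$ lead to the ball centred at $z$. In this
environment, therefore,
\[
 \PP(0\lr\Lambda_r(z))\geq K^{-o(1)}\PP(0\lr\partial\Lambda_{10r})-C/N.
\]
Let $h=\min(1,2h_-)$. By \eqref{eq:stack},
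$f(Z_h,r)\leq2^{-K^\beta/11}$. Average over the configurations in $\cP$ that
have $0\lr\partial\Lambda_r$. These have probability at most
$K^{o(1)}\theta_L$, so the two additive errors are negligible. Together with
\eqref{eq:mass} this gives
\[
 \PP\bigl(\cP,\ \mathfrak m(0)\leq2/h_+,\
 0\lr Z_h\cap\Lambda_{2r}(z)\text{ in }\Lambda_{201r}\bigr)
 \geq K^{-\beta-o(1)}\theta_L.
\]
By a union bound over the ghost vertex and translation invariance, the left
side is at most
\[
 h\,\E\,\#\{y\in Z_\cP\cap\Lambda_{2r}(-z):\mathfrak m(y)\leq2/h_+,\
 y\lr0\text{ in }\Lambda_{201r}(y)\}.
\]
Any two points in this set are connected within distance $500r$ of either one.
So the set has at most $2/h_+$ elements. By \eqref{eq:hratio} and the choice
of $\beta$,
\begin{equation}\label{eq:transport}
 \PP\bigl(0\lr Z_\cP\cap\Lambda_{2r}(-z)\text{ in }\Lambda_{400r}\bigr)
 \geq K^{-1/8-o(1)}\theta_L.
\end{equation}

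\step{Completion of the induction.}
Given $W$, apply \eqref{eq:relay} to the level set $\{x:\dist(x,W)=100r\}$.
Take for $X$ the edges touching $W^{10r}$, and take $T=Z_\cP\cap W^{5r}$. Use the
events in \eqref{eq:transport}, with $z$ running through an $r$-net of
$\partial\Lambda_{100r}$. If $o\lr W$, then $o$ reaches the level set without
using $X$. As before we get $f(Z_\cP,2000r)\leq1-K^{-1/4-o(1)}$. Since
$r\leq L/K^{3/2}$, \eqref{eq:stack} with $n=K^{1/3}$ gives
$f(Z_\cP,L/K)\leq\frac12$. This is $\mathrm H(K)$.

\step{The last scale.}
Take the triple from $\mathrm H(\lambda^5)$. Now $\bar w=L/\lambda$ and
$\theta_{r/4}\leq(1+\eta^2)\theta_L$ for some $\eta=o(1)$. Let $\rho=L/100$ and
$s=\rho/(2d^2)$. Define $g_u$ from the event $0\lr\partial\Lambda_s$. Then
$\E g_u\geq\theta_L$ and $\PP(g_u>0)\leq(1+\eta^2)\theta_L$. Hence
$\PP(g_u\geq1-\eta)\geq(1-\eta)\theta_L$. When $g_u\geq1-\eta$, the Harris
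inequality shows that some $\cE^F$ has conditional probability at least
$t=1-\eta^{1/(d2^d)}$. By symmetry, for each fixed $F$ this happens with
probability at least $\theta_L/(d2^{d+1})$ on average over $u$. So every $\cE^F$ is
$t$-predictable, with $t=1-o(1)$. By the last assertion of
Lemma~\ref{lem:relay}, a steering step at radius $\rho$ fails with probability
$o(1)$. Covering $\Lambda_\rho$ by $C$ balls and using $C$ steps from each gives
$v(\rho)=o(1)$. For large $N$ this contradicts Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Many small cuts}
\begin{lemma}\label{lem:cuts}
Let $\rho\geq0$ and $r,n,k\geq1$. With probability at least
$1-\bigl(n(k+|\Lambda_\rho|)\theta_r\bigr)^{k+1}$ there are sets
\[
 \Lambda_\rho\subset S_1\subset\dots\subset S_n\subset\Lambda_{\rho+(n+k)(r+1)}
\]
whose open boundaries $\partial_\omega S_i$ are disjoint and have at most $k$
edges each.
\end{lemma}
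\begin{proof}
Let $Y_t$ be the complement of $\Lambda_{\rho+t(r+1)}$. Among the sets that
contain a given set $Z$ and avoid a given set $Y$, consider those with the fewest open
boundary edges. By submodularity there is a smallest one, which we call $S(Z,Y)$. Let
$\mathcal I(S,Y)$ be the event that there are $|\partial_\omega S|$
edge-disjoint open paths from $S$ to $Y$. By submodularity and Menger's
theorem, $S(Z,Y)=S$ if and only if $\mathcal I(S,Y)$ occurs and every $S'$ with
$Z\subset S'\subsetneq S$ has a larger open boundary. The latter condition
involves only edges touching $S$.

We run an exploration with states $(S,Y_t)$, in which the edges touching $S$ are
revealed. It starts at $(S(\Lambda_\rho,Y_1),Y_1)$ and has two moves. A
\emph{shift} replaces the state by $(S(S,Y_{t+1}),Y_{t+1})$. An \emph{advance}
replaces it by $(S(Z,Y_t),Y_t)$, where $Z$ consists of $S$ and the outer
endpoints of $\partial_\omega S$.

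In every state $(S,Y)$, the unrevealed edges have the product law conditioned
on $\mathcal I(S,Y)$. This follows by induction from the characterization
above. Indeed, let $(S',Y')$ be the next state. On $\mathcal I(S',Y')$, the old
event $\mathcal I(S,Y)$ holds exactly when there are $|\partial_\omega S|$
edge-disjoint paths from $S$ to $Y\cup(S')^c$. This is determined by the edges
touching $S'$.

A shift either leaves $S$ unchanged or strictly decreases
$|\partial_\omega S|$. We shift until $S$ is unchanged, then advance, and
repeat. So $Z$ is at distance at least $r$ from $Y_t$ at each advance. Suppose
an advance increases $|\partial_\omega S|$ by at least $j$. Augmenting the
existing flow shows that $\mathcal I(S,Y_t)$ occurs disjointly from $j$
edge-disjoint paths from $Z\setminus S$ to $Y_t$. By the BK inequality, this has
conditional probability at most $(|\partial_\omega S|\theta_r)^j$. Similarly,
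the initial boundary has at least $j$ edges with probability at most
$(|\Lambda_\rho|\theta_r)^j$.

Let $S_1$ be the initial set and $S_2,\dots,S_n$ the results of the first $n-1$
advances. Their boundaries are disjoint. Consider the sum of the initial boundary size and
all the increases. There are at most $n^{k+1}$ ways to distribute $k+1$ among
$n$ steps. So the sum exceeds $k$ with probability at most
$(n(k+|\Lambda_\rho|)\theta_r)^{k+1}$. If it does not, all boundaries have at
most $k$ edges and there are fewer than $n+k$ shifts.
\end{proof}

\subsection{Cuts made of links}
Let $L$ be large and put $\mu=\log\log L$. Fix $E\in I_*$. We use links with
$M=4\cdot10^4\lceil\mu^9\rceil$ and with centres in $10g\Z^d$, so that their
cubes are disjoint.

\begin{proposition}\label{prop:linkcuts}
Let $\mu^{-6}\leq\gamma\leq1$, $R=L^\gamma$, $0\leq\rho\leq R^{\mu^{-3}}$ and
$k=\lceil\mu^3/\gamma\rceil$. For large $L$, the following holds with probability at least
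$1-L^{-\mu/7}$. There are at least $L^{\gamma^2\mu^{-5}/40}$ nested sets between
$\Lambda_\rho$ and $\Lambda_R$ with disjoint open boundaries. Each boundary consists of
at most $2k$ central edges of links whose cubes lie in
$\Lambda_{R-1}\setminus\Lambda_{\rho+1}$.
\end{proposition}
\begin{proof}
Put $D'=C(k^4+g)$ with a large $C$, and $D=(3k+3)D'$. Thus $D\leq\mu^C$. Mark each
edge touching $\Lambda_{R/2}\setminus\Lambda_{\rho+2D}$ with probability $s$. Mark
each centre whose cube lies in $\Lambda_{R-1}\setminus\Lambda_{\rho+1}$ with
probability $t$. All marks are independent. An open edge is \emph{weak} if it is
marked, or if it is the central edge of a link with a marked centre. Let $\cA$ be
the event that there is a set $U$ with $\Lambda_\rho\subset U\subset\Lambda_R$ such that
$\partial_\omega U$ consists of at most $k$ edges, all weak. This event is
increasing in the marks. We will show that
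\begin{equation}\label{eq:AG}
 \partial_s\PP_{s,t}(\cA)\leq e^{CD^d}\partial_t\PP_{s,t}(\cA),
 \qquad s,t\leq\tfrac12.
\end{equation}

Assume this for now. Apply Lemma~\ref{lem:cuts} with $\rho+2D$ in place of
$\rho$, with $r=R^{1/2}$, and with $n=R^{\mu^{-2}/8}$.
Proposition~\ref{prop:onearm} gives $\theta_r\leq n^{-4}$, and
$k+|\Lambda_{\rho+2D}|\leq n$. So the lemma fails with probability at most
$n^{-2k}\leq L^{-\mu/4}$. With $s=n^{-1/(2k)}$, one of its $n$ cuts is entirely
marked except with probability $e^{-\sqrt n}$. Integrating \eqref{eq:AG} along
a segment gives
\[
 \PP_{0,t}(\cA)\geq\PP_{s,0}(\cA)\geq1-2L^{-\mu/4},\qquad t=e^{CD^d}s.
\]
Note that $1/s\geq L^{\gamma^2\mu^{-5}/32}$, whereas $e^{CD^d}\leq e^{\mu^C}$.

Now give each centre one of $n_0=\lfloor1/t\rfloor$ colours, uniformly at
random. With probability at least $1-L^{-\mu/7}$, each colour provides a set
$U_i$ as in $\cA$. Their open boundaries are disjoint. The sets
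$\{x:\#\{i:x\notin U_i\}<j\}$, for $1\leq j\leq n_0$, are nested. Their open
boundaries are disjoint and lie in $\bigcup_i\partial_\omega U_i$. At least half
of them have at most $2k$ boundary edges, as required.

\step{Preparing the surgery.}
We prove \eqref{eq:AG} by Russo's formula. Suppose the mark of an edge $e$ is
pivotal, and let $z$ be a centre nearest to $e$. It suffices to make the mark
of $z$ pivotal by changing edges in $\Lambda_D(z)$ and removing marks there.
Such a map has multiplicity at most $e^{CD^d}$ and changes probabilities by at
most this factor.

Leave $e$ unmarked. There is a set $U$ whose open boundary $\Pi$ has at most $k$
edges, contains $e$, and is otherwise weak. Since $\cA$ fails, the max-flow
min-cut theorem gives $k+1$ open self-avoiding paths from $\Lambda_\rho$ to
$\Lambda_R^c$ that use no weak edge twice. We now measure positions from $z$.
Among the annuli $\{jD'\leq|x|<(j+1)D'\}$ with $1\leq j\leq3k+2$, there is one
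that contains no endpoint of an edge of $\Pi$, and does not contain the point of any of these paths closest to $z$. Put
$\rho_1=jD'+1$ and $\rho_2=\rho_1+D'/2$. Remove the marks from all edges
touching $\Lambda_{\rho_2}$ and from all centres whose cube is within distance
one of it. The edges of $\Pi$ outside $\Lambda_{\rho_1}$ stay weak, and there are
at most $k-1$ of them. We will change only edges inside $\Lambda_{\rho_2}$.

\step{The case $d\geq3$.}
A path that meets $\Lambda_{\rho_2}$ also meets $\Lambda_{\rho_1}$. Follow each such
path from both of its ends until it first hits $\Lambda_{\rho_1}$. This gives
$b\leq2k+2$ \emph{half-paths}. Assign $b$ of the spheres
$\partial\Lambda_{\rho_1+i}$, $1\leq i\leq b^2$, to each half-path. On each
sphere choose a point $z_i$ of the half-path to which it is assigned. Choose
$y\in[0,2b^4]$ such that no $z_i$ has its second coordinate in $[y+1,y+b^2]$.

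Let the $i$-th spoke be $\{(x_1,y+i,0,\dots,0):\rho_1\leq x_1\leq\rho_1+i\}$.
The $i$-th sphere stays connected when the other spokes are removed. Join $z_i$
to its spoke in what remains, and follow the spoke to its \emph{root} on
$\partial\Lambda_{\rho_1}$. This gives $b^2$ disjoint self-avoiding \emph{rays},
and each half-path meets at least $b$ of them.

Form a bipartite multigraph with one edge for each meeting of a half-path and
a ray. A half-path prefers earlier meetings, and a ray prefers meetings closer
to its root, with ties broken arbitrarily. Take a stable matching \cite{GS}. Every
half-path is matched, since otherwise it would meet an unmatched ray. Follow each
half-path up to its matched meeting, and then follow the ray to the root. By
stability, the used part of a ray beyond its meeting point avoids all the
retained parts of half-paths. Put this part of the ray on the same side of $U$
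as its meeting point.

Keep these new half-paths open. Place a link at $z$. In
$\Lambda_{\rho_1-1}\setminus\Lambda_g$, join the used roots that belong to $U$ to
the end $-(g+1)e_1$ of the link, through the region $x_3>0$. Join the other
used roots to the end $(g+1)e_1$, through the region $x_3<0$. Close all other edges
inside $\Lambda_{\rho_2}$.

The two sides are now joined inside $\Lambda_{\rho_2}$ only by the central edge.
So $\cA$ occurs if $z$ is marked. If $z$ is unmarked, the $k+1$ paths can be
rerouted through edges that are not weak. So $\cA$ fails.

\step{The case $d=2$.}
We may take $U$ and its complement to be connected in $\Z^2$, since this only shrinks
$\Pi$. The edge boundary of $U$ is then dual to a simple circuit around the
source cube, and this circuit crosses $e$. Consider its excursions out of the square
$\Lambda_{\rho_2}$. By additivity of winding numbers, one of them surrounds the
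source cube when it is closed up inside the square. It begins and ends at two
distinct faces of the square.

Place a link at $z$. Join these two faces by disjoint dual paths to the top and
to the bottom of the cube of the link. Close the edges that the dual paths
cross, together with the two edges through which the excursion leaves and enters
the square. Open all other edges inside $\Lambda_{\rho_2}$ that do not touch
the cube of the link.

The excursion, the two dual paths and a dual path through the central edge
form a circuit. It shows that $\cA$ occurs if $z$ is marked. If $z$ is
unmarked, all of $\partial\Lambda_{\rho_2}$ is connected by edges that are not
weak. The $k+1$ paths can then be rerouted, so $\cA$ fails. This proves
\eqref{eq:AG}.
\end{proof}

\subsection{Decay at the threshold}
\begin{proposition}\label{prop:critical}
For every $q>0$, all large $L$ and all $E\in I_*$,
\[
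 \PP_{p_c}\bigl(\Theta_{L,0}(E)>L^{-q}\bigr)\leq\tfrac12L^{-q}.
\]
\end{proposition}
\begin{proof}
Fix $x,y\in\Tt_L$ at distance at least $L^{1/2}$. Put $R_1=L^{\mu^{-6}}$ and
$R_2=L^{1/3}$. Apply Proposition~\ref{prop:linkcuts} around each of $x$ and $y$,
once with $(\rho,R)=(0,R_1)$ and once with $(\rho,R)=(R_1,R_2)$. Take
complements of the sets around $y$. Except with probability $4L^{-\mu/7}$, we
obtain a chain as in Proposition~\ref{prop:chain}. It has
$n\geq L^{\mu^{-5}/360}$ cuts, and its first and last $n_1=(\log L)^2$ cuts
lie within distance $R_1$ of $x$ and $y$, respectively.

Condition on the positions of the links in the four annuli, and on the whole
configuration apart from their settings. We may put the detached end of each
side comb on the same side of every cut as its terminal. The chain can then be
chosen independently of these settings. Proposition~\ref{prop:chain} gives
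$|G(x,y)|\leq\exp(CR_1^{2d}-n/2)\leq L^{-q}$, except with probability
$2^{2-n_1}$. A union bound over $x$ and $y$ completes the proof.
\end{proof}

\section{The lattice argument}\label{sec:msa}
Fix $q=10^4d^3$ and $\alpha=200d^2$. Given $E\in I_*$, call $x$
\emph{$r$-good} if $\Theta_{r,x}(E)\leq r^{-q}$, and \emph{$r$-bad} otherwise.

\begin{proposition}\label{prop:induction}
For every sufficiently large $r_0$ there is $L_0$ with the following property.
Let $p\in[p_c,3/4]$, $E\in I_*$ and $L\geq L_0$. Suppose that
$\PP_p(0\text{ is $r$-bad})\leq r^{-q}$ for all $r_0\leq r<L$. Then
\begin{equation}\label{eq:strong}
 \PP_p\bigl(\Theta_{L,0}(E)>e^{-L^{1/4}}\bigr)\leq e^{-L^{1/(2\alpha)}}.
\end{equation}
\end{proposition}

We prove this in the next three subsections. We work on $\Tt=\Tt_L$, and
constants may depend on $r_0$ once it has been fixed. The \emph{scales} are the numbers
$r_0,2r_0,4r_0,\dots,\ell$, where $\ell$ is the largest one not exceeding
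$L^{1/\alpha}$. Put $\epsilon=|\Tt|^{-10}$. For large $L$ we have
$\ell^{-q/2}\leq\epsilon^2$. By \eqref{eq:poisson}, if $x$ is $r$-good and
$\psi$ is a solution on $\Lambda_{r-1}(x)$, then
\begin{equation}\label{eq:interior}
 |\psi(u)|\leq r^{-q/2}\max_{r-1\leq|v-x|\leq r}|\psi(v)|,\qquad|u-x|\leq3r/4.
\end{equation}

\subsection{Regular configurations}
A configuration is \emph{clean} if all vertices are $\ell$-good. A vertex is
\emph{tame} if it is good at every scale. A \emph{chain} is a sequence of
vertices in which each step starts from a vertex that is $r$-bad for some scale $r$ and has
length at most $2r$. A configuration is \emph{regular} if it satisfies two
conditions. First, no chain has its ends at distance $\ell$ or more. Second,
the configuration is clean, and it stays clean under any change of the edges
touching a single cube $\Lambda_{r_0}(x)$.

\begin{lemma}\label{lem:regular}
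\leavevmode
\begin{enumerate}
\item[(a)] In a clean configuration, $|G(u,v)|\leq\epsilon^2$ for
$|u-v|\geq\ell/8$. If $v$ is tame, then $|G(u,v)|\leq1$ for $|u-v|\geq r_0$.
\item[(b)] In a regular configuration, let $\psi$ be a solution on
$\Lambda_{2\ell}(u)$ with $\psi(u)\neq0$. Then $|\psi(x)|\geq|\psi(u)|$ for some
tame $x\in\Lambda_\ell(u)$.
\item[(c)] The configuration is regular with probability at least $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\psi=G(\cdot,v)$ and $M=\max_{|u-v|\geq\ell/8}|\psi(u)|$. Suppose first that
$\ell/8\leq|u-v|\leq3\ell/4$. Apply \eqref{eq:interior} to
$\psi-G_{\ell,v}(\cdot,v)$, which is a solution on $\Lambda_{\ell-1}(v)$. This
gives
\begin{equation}\label{eq:maxprinciple}
 |\psi(u)|\leq2\ell^{-q}+\ell^{-q/2}M.
\end{equation}
If $|u-v|>3\ell/4$, apply \eqref{eq:interior} to $\psi$ with a centre $x$ such
that $|x-u|\leq3\ell/4$ and $|x-v|\geq5\ell/4$. This gives
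\eqref{eq:maxprinciple} again. Hence $M\leq4\ell^{-q}$.

Now let $v$ be tame, and suppose that $|\psi(u)|\leq1$ for $|u-v|\geq r/2$. The
first argument, applied at scale $r$, extends this bound to $|u-v|\geq r/4$.
Descend through the scales.

(b) If $u$ is not tame, let $r<\ell$ be its largest bad scale. Then $u$ is
$2r$-good, so $|\psi(u')|\geq2|\psi(u)|$ for some $u'\in\Lambda_{2r}(u)$.
Iterating gives a chain. It stays in $\Lambda_\ell(u)$ and must end at a tame
vertex.

(c) The condition on cleanness fails with probability at most
$C|\Tt|^2\ell^{-q}=o(1)$. For chains we follow Gou\'er\'e \cite{GouereBoolean}.
Let $\pi(r)$ be the probability that a chain using only scales at most $r$ leads
from $\Lambda_r$ out of $\Lambda_{100r}$. Consider a chain counted by
$\pi(16r)$. It either uses a scale larger than $r$, or it realizes two
independent translates of the event defining $\pi(r)$. These translates are centred near
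the spheres of radii $500r$ and $1000r$. Thus
\[
 \pi(16r)\leq C\pi(r)^2+Cr^{d-q},
\]
with $C$ depending only on $d$. Since $\pi(r_0/2)=0$ and $r_0$ is large, we get
$\pi(r)\leq Cr^{d-q}$ along the sequence $r=16^jr_0/2$. Take the largest such
$r\leq\ell/200$. A chain with ends at distance $\ell$ then exists with
probability at most $C|\Tt|r^{d-q}=o(1)$.
\end{proof}

\subsection{Removing resonances}
Fix a nonempty deterministic set $Q\subset\Tt$. Put $S_j=Q^{10\ell j}$,
$T_j=S_j\setminus S_{j-1}$ and $\|\cdot\|_j=\|\cdot\|_{T_j}$. Let $\cH_j$ be the
space of real functions on $\Tt$ that are solutions on $S_j$. Define $n_j$ to
be the largest dimension of a subspace of $\cH_j$ on which the quadratic form
\[
 \mathfrak q_j(\psi)=\|\psi\|_{j-1}^2-\|\psi\|_j^2
\]
is positive definite. So $n_j$ counts the solutions that decay away from $Q$. It
is determined by the edges touching $S_j$. Suppose all vertices of $T_{j-1}$ are
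$\ell$-good. Then \eqref{eq:interior} gives
$\|\psi\|_{j-1}\leq|\Tt|\epsilon^2(\|\psi\|_{j-2}+\|\psi\|_j)$ on $\cH_j$. Hence
\begin{equation}\label{eq:monotone}
 \mathfrak q_j(\psi)>0\ \Longrightarrow\
 \|\psi\|_{j-1}\leq3|\Tt|\epsilon^2\|\psi\|_{j-2},\qquad\text{and therefore}\quad
 n_j\leq n_{j-1}.
\end{equation}

The next lemma takes the place of a Wegner estimate.

\begin{lemma}\label{lem:drop}
For every $j\geq0$, conditionally on the edges touching $S_j$, the event
\[
 \{n_{j+4}=0\}\cup\{n_{j+11}<n_{j+4}\}
\]
has probability at least $c\ell^{-d}$.
\end{lemma}
\begin{proof}
Replacing $Q$ by $S_j$, we may assume $j=0$. Let $\hat\omega$ be obtained from
$\omega$ by resampling the edges touching $S_0$, and let $\hat G$ be its Green
function. It is independent of the conditioning, so it is regular with
probability at least $1/2$. Outside $S_1$, the two configurations have the same
equations and the same good vertices.

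\step{The resonant class.}
Suppose $n_4>0$. Choose a maximal positive subspace of $\cH_4$ and a nonzero
$\psi_0$ in it, as functions of the edges touching $S_4$. Let
$\mathcal N\subset\cH_4$ be the $\mathfrak q_4$-orthogonal complement of this
subspace. It has codimension $n_4$, and $\mathfrak q_4\leq0$ on it. Put
$\cA=(\psi_0+\mathcal N)\cap\cH_5$. Changing a member of $\cA$ outside
$S_5^1$ (the $1$-neighbourhood of $S_5$) leaves it in $\cA$.

If $\hat\omega$ is clean and $\varphi,\varphi'\in\cA$, then
\begin{equation}\label{eq:P}
 |\varphi-\varphi'-\hat Gh|\leq\epsilon\|h\|_1\quad\text{outside }S_2,
 \qquad h=(A-E)(\varphi-\varphi').
\end{equation}
Indeed, $\chi=\varphi-\varphi'-\hat Gh$ is a solution outside $S_1$. By
\eqref{eq:interior},
$\max_{S_3^c}|\chi|\leq\epsilon^2\max_{T_3}|\chi|$. Since $h$ vanishes on $S_5$,
we have $|\hat Gh|\leq\epsilon^2\|h\|_1$ on $S_4$. Since
$\varphi-\varphi'\in\mathcal N$, it follows that
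$\|\chi\|_3\leq\|\chi\|_4+2|\Tt|\epsilon^2\|h\|_1$. These bounds give
\eqref{eq:P}.

Suppose now that $\hat\omega$ is clean and $n_{11}\geq n_4>0$. By
\eqref{eq:monotone}, there is a subspace of $\cH_{11}$ of dimension $n_4$ on which
$\mathfrak q_{11},\dots,\mathfrak q_4$ are all positive. It meets $\mathcal N$
only at zero, so it meets $\cA$. Multiply a common element by $\one_{S_{10}}$.
We obtain $\psi\in\cA\cap\cH_9$, which we call a \emph{resonance}. With
$O=\Tt\setminus S_9$, \eqref{eq:monotone} gives
\begin{equation}\label{eq:outer}
 \mathfrak e(\psi):=\|(A-E)\psi\|_1+\|\psi\one_O\|_1
 \leq\epsilon\max_{T_9}|\psi|\leq\epsilon\max_{T_7}|\psi|.
\end{equation}
The function $(A-E)\psi$ is supported at distance at least $\ell$ from $T_9$.
If $\hat\omega$ is regular, Lemma~\ref{lem:regular}(b) gives a tame vertex
$\bar x$ within distance $\ell$ of $T_7$ such that
$|\psi(\bar x)|\geq\max_{T_7}|\psi|>0$. We fix $\psi$ and $\bar x$ as functions of
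$(\omega,\hat\omega)$.

\step{Free variables.}
Partition the vertices within distance $\ell$ of $T_7$ into at most $C\ell^d$
classes, in each of which all distances are at least $10\ell$. Choose one class
uniformly. For $x$ in this class put $D_x=\Lambda_{r_0}(x)$, and generate the
edges touching $D_x$ as follows. With a small probability $c>0$, declare $x$
\emph{active}. In that case sample these edges from $\PP_p$, choose
$U_x\subset D_x$ uniformly, and close the edges touching $U_x$. Otherwise
sample them from the law that makes the overall distribution equal to $\PP_p$.
This is possible if $c$ is at most the smallest probability of a configuration
of these edges.

Given $(\omega,\hat\omega)$, each vertex within distance $\ell$ of $T_7$ is
active with probability at least $c\ell^{-d}$, as one sees by taking
$U_x=\varnothing$. Let $\cE$ be the event that $n_{11}\geq n_4>0$, that
$\hat\omega$ is regular, and that $\bar x$ is active. Then
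\begin{equation}\label{eq:Elower}
 \PP(\cE)\geq c\ell^{-d}\,\PP(n_{11}\geq n_4>0,\ \hat\omega\text{ is regular}).
\end{equation}

Let $A^+$ be the adjacency operator before the edges touching the sets $U_x$
are closed. Let $\Gamma$ be the union of the active cubes, and let
$U=\bigcup_xU_x$. Choose a minimizer $\varphi$ in
\[
 J=\min\{\|(A^+-E)\varphi\|_1:\varphi\in\cA,\ \varphi=0\text{ on }\Gamma\}.
\]
Put $h=(A^+-E)\varphi$. Let $x_*$ be an active vertex that maximizes
$\|h\one_{\Lambda_\ell(x)}\|_1$, and write $D=D_{x_*}$. These objects are defined on
$\cE$, and they \emph{do not depend on the sets $U_x$}. We will prove the following.
\begin{quote}
Fix all variables except $U_{x_*}$. If $\cE$ occurs for some value of $U_{x_*}$,
then $n_{11}<n_4$ for another value.
\end{quote}
This gives $\PP(n_{11}<n_4)\geq2^{-|D|}\PP(\cE)$. Let $P$ be the probability
in the lemma. By \eqref{eq:Elower} we get $P\geq c\ell^{-d}(\frac12-P)$, which
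proves the lemma.

\step{A lower bound for $J$.}
From now on $\omega$, $A$, $U$ and $\psi$ refer to the value for which $\cE$
occurs. We have $(A-E)\varphi=h\one_{U^c}$, and this function vanishes on
$\Lambda_{r_0-1}(\bar x)$. Apply \eqref{eq:P} to $\varphi$ and $\psi$ at the tame
vertex $\bar x$. Lemma~\ref{lem:regular}(a) gives
$|\psi(\bar x)|\leq2(J+\mathfrak e(\psi))$. By \eqref{eq:outer},
\begin{equation}\label{eq:Jlower}
 0<\max_{T_7}|\psi|\leq4J.
\end{equation}

\step{Making the resonance vanish on $D$.}
Let $A^0$ be the operator obtained with $U_{x_*}=\varnothing$, and put
$H=A^0-E-i\one_O$. Choose $U_*\subset D$ to maximize
$|\det H_{\Tt\setminus U_*}|$. This determinant is nonzero because $E$ is
transcendental. Let $\mathcal R$ be the inverse of $H_{\Tt\setminus U_*}$. For
$u\in D\setminus U_*$ put $a_u=\delta_u$. For $u\in U_*$ let $a_u$ be the
restriction of $A^0\delta_u$ to $\Tt\setminus U_*$. Adding $u$ to $U_*$ multiplies
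the determinant by $\langle a_u,\mathcal Ra_u\rangle$, and removing $u$ from $U_*$
multiplies it by $-E-\langle a_u,\mathcal Ra_u\rangle$. By maximality,
\begin{equation}\label{eq:ward}
 \|\mathcal Ra_u\|_O^2=\Imn\langle a_u,\mathcal Ra_u\rangle\leq1,\qquad u\in D.
\end{equation}

Let $A'$ be the operator obtained with $U_{x_*}=U_*$. Its resampled
configuration is clean, because $\hat\omega$ is regular. Suppose, for a
contradiction, that $n_{11}\geq n_4$ for $A'$ as well. Let $\psi'\in\cA$ be a
resonance for $A'$, and let $\mathfrak e'$ be the quantity in \eqref{eq:outer} for
it. Since $E\neq0$, the function $\psi'$ vanishes on $U_*$ and on the other sets
$U_x$. Moreover, $H_{\Tt\setminus U_*}\psi'$ is supported in $O$ and has norm at
most $\mathfrak e'$. So \eqref{eq:ward} gives
$|\langle a_u,\psi'\rangle|\leq\mathfrak e'$ for all $u\in D$. It follows that both
$\psi'$ and $A^+\psi'$ are $O(\mathfrak e')$ on $D$.

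Put $\psi''=\psi'\one_{D^c}\in\cA$. For the \emph{original} operator $A$ we now have
\begin{equation}\label{eq:silent}
 \|(A-E)\psi''\|_1+\|A^+\psi''\|_D\leq C\mathfrak e'.
\end{equation}
The function $(A-E)(\psi''-\psi)$ is supported at distance at least $\ell$ from
$T_9$. By \eqref{eq:P} and Lemma~\ref{lem:regular}(a),
$|\psi'-\psi|\leq C\epsilon(\mathfrak e'+\mathfrak e(\psi))$ on $T_9$. Combining
this with \eqref{eq:outer} for both resonances and with \eqref{eq:Jlower}, we get
\begin{equation}\label{eq:small}
 \mathfrak e'\leq C\epsilon J.
\end{equation}

\step{A better competitor.}
Let $B$ be the union of the cubes $\Lambda_\ell(x)$ over the active $x\neq x_*$.
Put $h''=h\one_{B\setminus U}$, and define
\[
 \varphi_1=\psi''+\one_{\{\dist(\cdot,S_5)\geq2\}}\hat Gh'',\qquad
 \varphi_2=\varphi_1\one_{\Gamma^c}.
\]
Then $\varphi_2\in\cA$, and $\varphi_2$ vanishes on $\Gamma$. All errors in what follows
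are pointwise. By Lemma~\ref{lem:regular}(a), \eqref{eq:silent} and
\eqref{eq:small},
\[
 (A-E)\varphi_1=h''+O(\epsilon J).
\]
Within distance one of $D$ we have $\varphi_1=\psi''+O(\epsilon J)$. Within
distance one of any other active cube, \eqref{eq:P} applied to $\varphi$ and
$\psi''$ gives $\varphi_1=\varphi+O(\epsilon J)$. Here we use that all of
$(A-E)(\varphi-\psi'')-h''$ is either of total size $O(\epsilon J)$ or at distance
at least $\ell/2$. In particular, $\varphi_2=\varphi_1+O(\epsilon J)$ everywhere.

Outside $U$ we have $A^+\varphi_2=A\varphi_2$. On $U_x$ with $x\neq x_*$ we
compare $\varphi_2$ with $\varphi$, and on $U_{x_*}$ we use \eqref{eq:silent}. In
all three cases,
\[
 (A^+-E)\varphi_2=h\one_B+O(\epsilon J).
\]
By the choice of $x_*$, we have $\|h\one_B\|_1\leq(1-|\Tt|^{-1})J$. Therefore
\[
 \|(A^+-E)\varphi_2\|_1\leq(1-|\Tt|^{-1}+C|\Tt|\epsilon)J<J.
\]
This contradicts the definition of $J$.
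\end{proof}

\subsection{The induction step}
\begin{proof}[Proof of Proposition~\ref{prop:induction}]
Goodness at scale $\ell$ is independent for vertices at mutual distances
greater than $3\ell$. So, except with probability
$(|\Tt|\ell^{-q})^\ell\leq e^{-2\ell}$, all $\ell$-bad vertices lie within
distance $3\ell$ of a nonempty set $Q$ with $|Q|\leq\ell$.

For a fixed $Q$, apply Lemma~\ref{lem:drop} with $j=11i$ for
$0\leq i<\ell^{2d+4}$. Except with probability $e^{-c\ell^{d+4}}$, its event occurs
more than $\ell^{d+2}$ times. This bound survives a union over the at most
$|\Tt|^{\ell+1}$ choices of $Q$. Now $n_4\leq|T_3|\leq\ell^{d+2}$, and $n_j$ is
nonincreasing by \eqref{eq:monotone}. So, with probability at least
$1-e^{-\ell}$, there is a set $Q$ as above with $n_j=0$ for $j=12\ell^{2d+4}$. Fix
this $Q$ and this $j$, and put $S=S_{j+2}$. Then $\ell\leq|S|\leq L^{1/40}$.

Split $S_j$ into \emph{parts}, joining two vertices when their distance is at
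most two. Each part has diameter at most $2|S|$. A solution on one part extends
by zero to a solution on the others. Since $n_j=0$, every solution on a part
$S'$ therefore satisfies
\begin{equation}\label{eq:growing}
 \|\psi\|_{T_{j-1}\cap S'}\leq\|\psi\|_{T_j\cap S'}.
\end{equation}

Let $v\notin S_{j+1}$ and $\psi=G(\cdot,v)$. Let $M$ be the maximum of
$|\psi(u)|$ over $u\notin S_{j-1}$ with $|u-v|\geq\ell/8$. By
\eqref{eq:growing}, $|\psi|\leq|\Tt|M$ on $T_{j-1}$. The proof of
\eqref{eq:maxprinciple} now gives $M\leq2\ell^{-q}+\epsilon^2|\Tt|M$, so
$M\leq1$. Next let $u\notin S_{j-1}$ with $|u-v|\geq4|S|$. By
\eqref{eq:interior} and \eqref{eq:growing}, there is $u'\notin S_{j-1}$ within
distance $3|S|$ of $u$ with $|\psi(u')|\geq2|\psi(u)|$. Iterating this,
\[
 |G(u,v)|\leq2^{1-|u-v|/(4|S|)},\qquad u,v\notin S_{j+1},\quad|u-v|\geq\ell.
\]
Finally, let $|x-y|\geq L^{1/2}$. If $x$ or $y$ lies in $S$, apply
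\eqref{eq:inside} to its connected component in $S$. The boundary edges of such
a component have both endpoints outside $S_{j+1}$. We get
\[
 |G(x,y)|\leq\exp\bigl(C|S|^2-cL^{1/2}/|S|\bigr)\leq e^{-L^{1/4}}.
\]
Since $\ell\geq L^{1/\alpha}/2$, this proves \eqref{eq:strong}.
\end{proof}

\subsection{From a fixed energy to localization}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $r_0$ so large that Proposition~\ref{prop:induction} applies and
Proposition~\ref{prop:critical} holds for all $L\geq r_0$. Let $L_0$ be the
corresponding constant, enlarged so that \eqref{eq:strong} implies
$\PP_p(0\text{ is $L$-bad})\leq L^{-q}$ for $L\geq L_0$. Choose
$\varepsilon_d\in(0,1/4)$ such that, for $p_c\leq p\leq p_c+\varepsilon_d$, the laws of the
edges in $\Lambda_{L_0+1}$ at $p$ and at $p_c$ differ by at most
$\frac12L_0^{-q}$ in total variation. This choice does not depend on $E$. By
induction on $L$, \eqref{eq:strong} holds for all such $p$, all $E\in I_*$ and all
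$L\geq L_0$. Put $\zeta_0=1/(2\alpha)$.

\step{An exponential rate.}
Let $\ell_0$ be large and $\ell_{i+1}=\ell_i^2$. Put $m_0=1/\ell_0$ and
$m_{i+1}=m_i(1-7\ell_i^{-1/2})$, so that $m_\infty=\inf_im_i>0$. We claim that
\begin{equation}\label{eq:exponential}
 \PP_p\bigl(\kappa_{\ell_i,x}(E)>e^{-m_i\ell_i}\bigr)\leq e^{-\ell_i^{\zeta_0/3}},
 \qquad E\in I_*.
\end{equation}
For $i=0$ this follows from \eqref{eq:poisson} and \eqref{eq:strong}. Assume it
for $\ell=\ell_i$, and consider the vertices $u\in\Lambda_{\ell^2}(x)$. All of them have
$\kappa_{\ell,u}\leq\frac12$, and those with $\kappa_{\ell,u}>e^{-m_i\ell}$ lie
within distance $2\ell$ of at most $\ell^{1/2}$ points, except with probability
\[
 (3\ell^2)^de^{-\ell^{\zeta_0}}
 +\bigl((3\ell^2)^de^{-\ell^{\zeta_0/3}}\bigr)^{\ell^{1/2}}
 \leq e^{-\ell^{2\zeta_0/3}}.
\]
Take a solution with $\psi(x)\neq0$. Starting at $x$, move repeatedly to a point that
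maximizes $|\psi|$ within distance $\ell$. The values increase strictly, so this
sequence visits each of the annuli $j\ell\leq|u-x|<(j+1)\ell$ with $j<\ell-1$. At
most $6\ell^{1/2}$ of these annuli contain an exceptional vertex. So at least
$\ell-7\ell^{1/2}$ steps gain a factor $e^{m_i\ell}$, which proves
\eqref{eq:exponential} for $i+1$.

\step{Eliminating the energy.}
For large $L$, let $\ell$ be a member of the sequence $(\ell_i)$ in
$[L^{\zeta_0/(6d)},L^{\zeta_0/(3d)}]$. Let $|x-y|\geq3L$. We claim that, with
probability at least $1-e^{-L^c}$,
\begin{equation}\label{eq:either}
 \text{for every }E\in I,\qquad\kappa_{L,x}(E)\leq e^{-L^{1/5}}\quad\text{or}\quad
 \kappa_{\ell,y}(E)\leq2e^{-m_\infty\ell}.
\end{equation}
The entries of $G_{L,x}$ are rational in $E$. So the set
$\{E\in I:\Theta_{L,x}(E)>e^{-L^{1/4}}\}$ is, up to finitely many points, a
union of at most $L^{4d}$ intervals. By \eqref{eq:strong} and Markov's
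inequality, their total length is at most $e^{-L^{\zeta_0}/2}$, except with
probability $Ce^{-L^{\zeta_0}/2}$. By \eqref{eq:poisson} and
Lemma~\ref{lem:lipschitz}, the first alternative in \eqref{eq:either} holds
outside the closures of these intervals.

Choose a point of $I_*$ in each interval. These points are independent of the
configuration near $y$. So \eqref{eq:exponential} gives
$\kappa_{\ell,y}\leq e^{-m_\infty\ell}$ at all of them, with probability at least
$1-L^{4d}e^{-\ell^{\zeta_0/3}}$. Since $\ell^{2d}\leq L^{2\zeta_0/3}$,
Lemma~\ref{lem:lipschitz} gives the second alternative on the closed intervals.
This proves \eqref{eq:either}.

\step{Dynamical localization.}
Let $L=\lfloor|x-y|/3\rfloor$ be large. Take a large cube $\Lambda$, and let $P_E$
denote the eigenprojections of $A_\Lambda$. The function $P_E\delta_y$ is
orthogonal to all eigenfunctions supported in $\Lambda_{L-1}(x)$. It is therefore a
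reduced solution there. The same holds with $x$ and $y$ exchanged. On the event
\eqref{eq:either},
\[
 |P_E(x,y)|\leq e^{-L^c}\Bigl(\sum_{u\in\Lambda_L(x)}|P_E(u,y)|
 +\sum_{v\in\Lambda_\ell(y)}|P_E(x,v)|\Bigr).
\]
For all $u$ and $v$ we have $\sum_E|P_E(u,v)|\leq1$. Hence
$|\langle\delta_x,e^{-itA_\Lambda}\delta_y\rangle|\leq CL^de^{-L^c}$ for all $t$.
Letting $\Lambda$ increase to $\Z^d$ proves (2). In particular,
$\sum_x\sup_t|\langle\delta_x,e^{-itA}\delta_y\rangle|^2<\infty$ almost surely for
every $y$. By the RAGE theorem \cite[Section~5.2]{Teschl}, the spectrum is pure
point.

\step{Decay of eigenfunctions.}
By the Borel--Cantelli lemma, the following holds almost surely for every $x$ and all large $L$:
\eqref{eq:either} is valid for all $y$ with $3L\leq|y-x|\leq7L$. In each eigenspace,
the closed span of the finitely supported eigenfunctions has an orthonormal basis
of finitely supported functions. Let $\psi$ be a normalized eigenfunction in
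the orthogonal complement of that span. It is a reduced solution on every finite set. Choose $x$ with
$\psi(x)\neq0$. The first alternative in \eqref{eq:either} then fails for all large
$L$. So the second one holds throughout the annulus, and iterating it gives
\[
 |\psi(y)|\leq(2e^{-m_\infty\ell})^{\lfloor L/\ell\rfloor},\qquad4L\leq|y-x|\leq6L.
\]
This proves (1) with $m=m_\infty/7$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
For $p<p_c$ all clusters are finite, so $A_\omega$ is a direct sum of finite
matrices and has pure point spectrum. For $p_c\leq p\leq p_c+\varepsilon_d$ the
spectrum is pure point by Theorem~\ref{thm:main}. Thus
$p_q\geq p_c+\varepsilon_d$. The inequality $p_q\leq p_{\rm ac}$ holds by
definition.
\end{proof}

\section*{Statement on the use of artificial intelligence}
This manuscript, including its proofs, was written by an AI system. It has not
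been refereed or formally verified.

\end{document}
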